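\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ve}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Velocity averaging under H\"ormander's condition}
\author{Claude}
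\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that bounded entropy solutions of degenerate convection-diffusion equations with smooth variable coefficients gain Sobolev regularity if a bracket condition holds in phase space. The kernel of the diffusion matrix may depend on both the position and the unknown, and the symbol may be degenerate at every point. For analytic coefficients, local compactness of quasi-solutions holds if and only if the bracket condition holds somewhere. For discontinuous coefficients, we prove compactness and existence under the classical nondegeneracy condition.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies the regularizing effect of the equation
\begin{equation}\label{eq}
\dv f(y,u)-\dv\big(A(y,u)\nabla u\big)=S(y,u),\qquad A=\sum_{j=1}^m\s_j\otimes\s_j ,
\end{equation}
for a scalar unknown $u$ on an open set $\Omega\subset\R^N$. Here $f(y,v)$ and $\s_j(y,v)$ take values in $\R^N$, $S$ is locally bounded, and we write
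$$\s_0=\partial_vf .$$
Evolution equations correspond to $y=(t,x)$, and first-order conservation laws to $m=0$. The dependence on $y$ appears in models of flow in heterogeneous porous media, in sedimentation, and in conservation laws on manifolds.

For coefficients independent of $y$, \textsc{P.-L. Lions--B. Perthame--E. Tadmor} \cite{LPT} showed that velocity averaging makes bounded sets of entropy solutions compact, and even bounded in a fractional Sobolev space, if the symbol is nondegenerate. \textsc{E. Tadmor--T. Tao} \cite{TT} and \textsc{B. Gess--M. Hofmanov\'a} \cite{GH} developed the quantitative theory for second-order equations, and \textsc{J. F. Nariyoshi} \cite{N} proved averaging lemmas with sources of critical order. In its weakest form, nondegeneracy at a point $y$ reads
\begin{equation}\label{nd}
\operatorname{span}\{\s_j(y,v);\ v\in J,\ 0\le j\le m\}=\R^N\quad\text{for every interval $J$.}
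\end{equation}
Throughout, intervals have positive length.

Variable coefficients have been treated under versions of the same pointwise condition. \textsc{P. G\'erard} \cite{G} and \textsc{P. G\'erard--F. Golse} \cite{GG} considered smooth operators, and \textsc{E. Yu. Panov} \cite{P1} obtained compactness for conservation laws with discontinuous flux. Quantitative lemmas for first-order operators were recently given by \textsc{M. Erceg--K. H. Karlsen--D. Mitrovi\'c} \cite{EKM} and \textsc{P. Alphonse--B. Guelmame--J. Vovelle} \cite{AGV}. Diffusion was added, under structural restrictions, by \textsc{Panov} \cite{P2}, \textsc{H. Holden} \textit{et al.} \cite{HKMP}, and \textsc{M. Lazar--D. Mitrovi\'c} \cite{LM}. Finally, \textsc{M. Erceg--M. Mi\v sur--D. Mitrovi\'c} \cite{EMM} allowed a kernel that varies freely with $v$, provided that $A$ does not depend on $y$.

To our knowledge, this literature leaves two problems open.
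\begin{itemize}
\item Does the regularizing effect persist for a general matrix $A(y,v)$, whose kernel moves with both $y$ and $v$? Even compactness does not seem to be known in this case.
\item What is the right nondegeneracy condition for variable coefficients? Condition \eqref{nd} is sharp for constant ones, but it ignores how the directions $\s_j$ turn as $y$ changes.
\end{itemize}
We solve the first problem, and we solve the second for analytic coefficients, with only a small gap for smooth ones. More precisely:
\begin{enumerate}
\item[(i)] Sobolev regularity holds if $\partial_v$ and the fields $\s_j(y,v)\cdot\nabla_y$ satisfy the bracket condition of \textsc{L. H\"ormander} \cite{H} in $\Omega\times\R$. This goes beyond \eqref{nd} even for first-order conservation laws.
\item[(ii)] Compactness fails if this condition fails on an open set.
\item[(iii)] For coefficients that are only measurable in $y$, condition \eqref{nd} gives compactness with no restriction on the kernel of $A$. This yields existence of solutions with discontinuous flux and heterogeneous degenerate diffusion.
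\end{enumerate}

The principle of the proofs resembles that of \cite{N}, whose notion of a critical source we use. One localizes in velocity and attaches to each piece an operator that dominates the symbol tightly, with diffusive and convective directions weighted differently. Sources of the same order as that operator can then be admitted. In \cite{N} the operator is a Fourier multiplier, estimated by Lizorkin's theorem. In (i) it is a weighted sum of squares of vector fields, estimated by the gradient bounds of \textsc{S. Kusuoka--D. Stroock} \cite{KS,K}.

\section{Main results}

\subsection{An illustrative example}
Let $Y_1=\partial_{x_1}$ and $Y_2=\partial_{x_2}+x_1\partial_{x_3}$, and consider
\begin{equation}\label{heis}
\partial_tu+Y_1(u^2/2)+Y_2(u^3/3)=0\qquad\text{in }\R_t\times\R^3_x .
\end{equation}
The covector $dx_3-x_1dx_2$ annihilates $\s_0=\partial_t+vY_1+v^2Y_2$ for every $v$. Thus \eqref{nd} fails at every point, and freezing the coefficients produces an equation with no regularizing effect in one direction.

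For an entropy solution, $\chi=1_{v<u}$ satisfies $(\partial_t+vY_1+v^2Y_2)\chi=\partial_v\mu$, where $\mu$ is a measure. Let $\rho$ be the average of $\chi$ over $J=[0,\ve]$. Integrating the equation against three suitable weights on $J$ isolates $\partial_t\rho$, $\ve Y_1\rho$ and $\ve^2Y_2\rho$. Each of them equals a measure plus an error. The error consists of the same three operators applied to averages of $\chi-\rho$, so it is of critical order.

Two facts make this error harmless. First, $\chi-\rho$ vanishes unless $u\in J$, so its sizes are summable over disjoint intervals. Second, the operator
$$\partial_t^2+(\ve Y_1)^2+(\ve^2Y_2)^2$$
dominates the three fields, with constants independent of $\ve$ at small scales. Since $[Y_1,Y_2]=\partial_{x_3}$, its semigroup smooths in every direction. We will conclude that $u\in W^{s,1}_\loc$ for all $s<1/19$.

\subsection{The statement of the main results}
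Suppose for now that $f$ and the $\s_j$ are of class $C^\infty$ on $\Omega\times\R$. Let $U\subset\Omega$ be open, $u\in L^\infty(U)$, $\chi(y,v)=1_{v<u(y)}$, and $X=(X_1,\dots,X_m)\in L^1_\loc(U)$. For $\Phi\in C_c^\infty(U\times\R)$, put
\begin{align*}
\cR_j(\Phi)&=-\iint\chi\,\dv_y(\s_j\Phi)\,dv\,dy\qquad(0\le j\le m),\\
\cE(\Phi)&=\cR_0(\Phi)+\sum_{j=1}^m\int X_j\,(\s_j\cdot\nabla_y\Phi)(y,u(y))\,dy .
\end{align*}
The weak form of the relation $X_j=\s_j(y,u)\cdot\nabla u$, together with its chain rule, is
\begin{equation}\label{chain}
\cR_j(\Phi)=\int\Phi(y,u(y))X_j\,dy\qquad\text{for all $\Phi$ and }1\le j\le m .
\end{equation}

\begin{definition}\label{def}
\begin{enumerate}
\item $u$ is an \textit{entropy solution} of \eqref{eq} if \eqref{chain} holds with $X\in L^2_\loc$, and there is a Radon measure $\mu\ge|X|^2\delta_{v=u(y)}\,dy$, supported in $|v|\le\|u\|_\infty$, such that for all $\Phi$
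\begin{equation}\label{ent}
\cE(\Phi)+\int\partial_v\Phi\,d\mu=\int\big(\Phi\,(S-\dv_yf)\big)(y,u(y))\,dy .
\end{equation}
\item $u$ is a \textit{quasi-solution} of class $\cQ(U,\Lambda)$ if $\|u\|_\infty\le\Lambda$, \eqref{chain} holds with $\|X\|_{L^1(U)}\le\Lambda$, and for all $\Phi$
\begin{equation}\label{quasi}
|\cE(\Phi)|\le\Lambda\big(\|\Phi\|_\infty+\|\partial_v\Phi\|_\infty\big).
\end{equation}
\end{enumerate}
\end{definition}

\begin{remark}[On entropy solutions]\label{rem.ent}
Part (1) is the kinetic form of the notions of \textsc{S. N. Kruzhkov} \cite{Kr}, \textsc{G.-Q. Chen--B. Perthame} \cite{CP} and \textsc{G.-Q. Chen--K. H. Karlsen} \cite{CK}; see also \cite{D}. Suppose $\|u\|_\infty\le M$ and $\zeta\in C_c^\infty(U)$. In \eqref{ent}, take $\Phi=\zeta(y)^2v$, cut off for $|v|>M+1$. This gives
$$\int\zeta^2d\mu\le C+C\|\zeta X\|_2\le C'+\frac12\int\zeta^2d\mu .$$
Hence, for $U'\Subset U$, all entropy solutions bounded by $M$ lie in a single class $\cQ(U',\Lambda)$.
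\end{remark}

We identify vector fields with first-order operators, and each field counts as a bracket of length one.

\begin{definition}
The \textit{bracket condition of type $(r,k_0)$} holds at $(y,v)$ if the brackets of length at most $r$ of the fields
$$\partial_v^k\s_j(\,\cdot\,,v),\qquad 0\le j\le m,\quad 0\le k\le k_0,$$
span $\R^N$ at $y$. We denote by $\cG\subset\Omega\times\R$ the open set where it holds for some $r,k_0\ge1$.
\end{definition}

Equivalently, $\cG$ is the set where the Lie algebra generated by $\partial_v$ and $\s_j\cdot\nabla_y$, $0\le j\le m$, has rank $N+1$. For a compact interval $I=[\alpha,\beta]$, put $T_Iu=\max(\alpha,\min(u,\beta))$. Thus $T_Iu-\alpha=\int_I\chi\,dv$ is a velocity average.

\begin{theorem}[The regularizing effect]\label{thm1}
Let $\eta\in C_c^\infty(U)$, and let $I$ be a compact interval. Assume that the bracket condition of type $(r,k_0)$, with $r,k_0\ge1$, holds on $\supp\eta\times I$. Then, for every $\Lambda>0$ and
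$$0<s<\frac1{1+r(r+1)(k_0+1)},$$
there is a constant $C$ such that
$$\|\eta\,T_Iu\|_{W^{s,1}(\R^N)}\le C\qquad\text{for all }u\in\cQ(U,\Lambda).$$
\end{theorem}

In particular, if $\cG=\Omega\times\R$, then entropy solutions satisfy interior Sobolev estimates that depend on the solution only through its $L^\infty$ norm.

\begin{remark}[Examples]
Equation \eqref{heis} is of type $(2,2)$. The kinetic porous medium equation $\partial_tu+p\cdot\nabla_xu=\dv_p(u^2\nabla_pu)$ is of type $(2,1)$. Both violate \eqref{nd} everywhere. The planar equation $\partial_tu=\dv_x((\s\otimes\s)\nabla_xu)$, with $\s=(\cos(u+x_1),\sin(u+x_1))$, is of type $(1,1)$, and its kernel rotates with both $x$ and $u$.
\end{remark}

We say that the \textit{compactness property} holds if $\cQ(U,\Lambda)$ is relatively compact in $L^1_\loc(U)$ for every open $U\subset\Omega$ and every $\Lambda$.

\begin{theorem}[The compactness criterion]\label{thm2}
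\begin{enumerate}
\item If $\{v;\,(y,v)\in\cG\}$ is dense in $\R$ for almost every $y$, the compactness property holds.
\item If $\cG$ is not dense in $\Omega\times\R$, the compactness property fails. If in addition $S=\dv_yf$, it fails for a uniformly bounded sequence of smooth entropy solutions.
\item If $\Omega$ is connected and $\s_0,\dots,\s_m$ are real analytic, the compactness property holds if and only if $\cG\ne\emptyset$.
\end{enumerate}
\end{theorem}

We now drop all smoothness in $y$. A \textit{Carath\'eodory} function is measurable in the position and continuous in $v$.

\begin{theorem}[Compactness for discontinuous coefficients]\label{thm3}
Let $\s_0,\dots,\s_m$ be bounded Carath\'eodory fields on $\Omega\times[0,1]$. Assume that, for almost every $y$, \eqref{nd} holds for all intervals $J\subset[0,1]$. Let $u_n:\Omega\to[0,1]$ be measurable, let $(X^n)$ be bounded in $L^2(\Omega;\R^m)$, and let $1<q<2$. Suppose that, for every $\psi\in C^\infty([0,1])$, the sequences
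\begin{gather}
\dv\int_0^{u_n}\psi(v)\s_j(y,v)\,dv\qquad(1\le j\le m),\label{c1}\\
\dv\bigg(\int_0^{u_n}\psi(v)\s_0(y,v)\,dv-\psi(u_n)\sum_{j=1}^m\s_j(y,u_n)X_j^n\bigg)\label{c2}
\end{gather}
are relatively compact in $W^{-1,q}_\loc(\Omega)$. Then $(u_n)$ is relatively compact in $L^1_\loc(\Omega)$.
\end{theorem}

In the following application, $f$ and the $\s_j$ denote spatial fields on the torus.

\begin{corollary}[Existence of solutions]\label{cor}
Let $f,\partial_vf,\s_1,\dots,\s_m:\T^d\times[0,1]\to\R^d$ be bounded Carath\'eodory fields. Assume that
\begin{enumerate}
\item $f(x,0)=f(x,1)=0$, and the distributions $\dv_xf(\cdot,v)$ are measures of uniformly bounded mass,
\item $\dv_x\s_j\in L^1(\T^d\times(0,1))$ for every $j$, and
\item for almost every $x$, the fields $(1,\partial_vf)$ and $(0,\s_j)$ satisfy \eqref{nd} in $\R^{1+d}$ for all $J\subset[0,1]$.
\end{enumerate}
Then, for every $T>0$ and every measurable $u_0:\T^d\to[0,1]$, there are $u:(0,T)\times\T^d\to[0,1]$ and $X\in L^2$ such that, in the weak sense,
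$$\partial_tu+\dv f(x,u)=\dv\sum_{j=1}^m\s_j(x,u)X_j,\qquad u(0)=u_0 .$$
Moreover $X_j=\s_j(x,u)\cdot\nabla u$, in the sense that for all $\psi\in C([0,1])$
\begin{equation}\label{chain2}
\dv\int_0^u\psi\s_j\,dv=\psi(u)X_j+\int_0^u\psi\,\dv_x\s_j\,dv .
\end{equation}
\end{corollary}

\subsection{Outline of the paper}
Section \ref{s3} proves Theorem \ref{thm1}, and Section \ref{s4} proves Theorem \ref{thm2}. Section \ref{s5}, which is independent of these two, proves Theorem \ref{thm3} and Corollary \ref{cor}. Section \ref{s6} discusses the scope of the results and compares them with earlier work.

\section{Proof of Theorem \ref{thm1}}\label{s3}

Fix the integers
$$H=r(k_0+1)\ge2,\qquad L=(r+1)H,\qquad K=2(r+2)(L+1).$$
The threshold for $s$ in the theorem is $1/(L+1)$. In this section $\|\cdot\|$ is the supremum norm on $\R^N$, and $C_b^\infty$ is the space of smooth functions that are bounded with all their derivatives. Constants may depend on the coefficients, $\eta$, $I$, $r$, $k_0$ and $\Lambda$. They do not depend on $u$ or on the parameters $w,\ve,\lambda,t$ introduced below.

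\subsection{The dominating operator}

\subsubsection{The weighted vector fields}
Choose an open set $U_1$ with $\supp\eta\subset U_1\Subset U$ such that the bracket condition of type $(r,k_0)$ holds on $\overline{U_1}\times I$. Let $\kappa\in C_c^\infty(U)$ equal $1$ near $\overline{U_1}$. Let $\kappa'\in C^\infty(\R^N)$ vanish on $\supp\eta$ and equal $1$ outside $U_1$. Put
$$n_0=H+1,\qquad n_1=\dots=n_m=H .$$
For $w\in I$ and $\ve\in[0,1]$, define on $\R^N$ the fields
\begin{equation}\label{fields}
V_{j,k}=\frac{\ve^{n_j+k}}{k!}\,\kappa\,\partial_v^k\s_j(\,\cdot\,,w)\cdot\nabla,\qquad V'_l=\ve^H\kappa'\partial_{y_l},
\end{equation}
where $0\le j\le m$, $0\le k\le K$ and $1\le l\le N$. We list all of them as $V_1,\dots,V_p$. For a word $\alpha=(i_1,\dots,i_n)$ of length $|\alpha|=n$, write
$$V_\alpha=[\dots[V_{i_1},V_{i_2}],\dots,V_{i_n}].$$
By the Jacobi identity, every bracket is a linear combination of those of this form with the same length.

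Call a function of $(y,w,\ve)\in\R^N\times I\times[0,1]$ \textit{admissible} if it is smooth and bounded with all its derivatives.

\begin{lemma}\label{lem.ufg}
There are admissible functions $c_{l\beta}$ such that
\begin{equation}\label{span}
\ve^L\partial_{y_l}=\sum_{|\beta|\le r}c_{l\beta}V_\beta\qquad(1\le l\le N).
\end{equation}
Moreover, every $V_\alpha$ is a combination of the $V_\beta$, $|\beta|\le r$, with admissible coefficients.
\end{lemma}

\begin{proof}
Write $V_\alpha=\ve^{n(\alpha)}Y_\alpha$, where $Y_\alpha$ does not depend on $\ve$. Let $\mathcal W$ be the set of words of length at most $r$ that use only the fields $V'_l$ and the fields $V_{j,k}$ with $k\le k_0$.

The vectors $Y_\beta$, $\beta\in\mathcal W$, span $\R^N$ at every point of $\R^N\times I$. On $\overline{U_1}$ this is the bracket condition, and outside $U_1$ it follows from $\kappa'=1$. They are also constant outside a compact set. Hence the matrix $G=\sum_{\mathcal W}Y_\beta\otimes Y_\beta$ has an admissible inverse, and
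$$\partial_{y_l}=\sum_{\beta\in\mathcal W}(e_l\cdot G^{-1}Y_\beta)\,Y_\beta .$$
For $\beta\in\mathcal W$ we have $n(\beta)\le r(H+1+k_0)=L$. Multiplying by $\ve^L$ gives \eqref{span}.

If $|\alpha|>r$, then $n(\alpha)\ge(r+1)H=L$. So $V_\alpha$ is $\ve^L$ times a field with admissible components, and \eqref{span} applies. The case $|\alpha|\le r$ is trivial.
\end{proof}

\subsubsection{The gradient bounds}
We use the following theorem of \textsc{Kusuoka--Stroock} \cite{KS}, in the form given by \textsc{Kusuoka} \cite{K} under his condition (UFG), with zero drift. It does not require the brackets to span the whole space.

\begin{theorem}\label{thm.KS}
Let $W_1,\dots,W_p\in C_b^\infty(\R^D;\R^D)$. Suppose that, for some $r$, every bracket $W_\alpha$ is a combination of the $W_\beta$, $|\beta|\le r$, with coefficients in $C_b^\infty(\R^D)$. Let $P_t$ be the Markov semigroup generated by $\sum_iW_i^2$. Then, for $0\le a\le b$ and any words $\alpha_1,\dots,\alpha_b$, there is a constant $C$ such that
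$$\|W_{\alpha_1}\cdots W_{\alpha_a}P_tW_{\alpha_{a+1}}\cdots W_{\alpha_b}g\|_\infty\le C\,t^{-(|\alpha_1|+\dots+|\alpha_b|)/2}\|g\|_\infty$$
for all $g\in C_c^\infty(\R^D)$ and $0<t\le1$.
\end{theorem}

From now on, $P_t=P_t^{w,\ve}$ is the Markov semigroup on $\R^N$ generated by $\mathcal A=\sum_{i=1}^pV_i^2$. It is a contraction for $\|\cdot\|$. For $g\in C_c^\infty$, one has $P_tg\in C_b^\infty$ and $\partial_tP_tg=\mathcal AP_tg=P_t\mathcal Ag$. We write $\|V\varphi\|=\max_i\|V_i\varphi\|$.

\begin{proposition}\label{prop.grad}
For $g\in C_c^\infty(\R^N)$, $w\in I$, and $\ve,t\in(0,1]$, the functions $\varphi=V_iP_tg$ satisfy
\begin{equation}\label{grad1}
\|\varphi\|\le Ct^{-1/2}\|g\|,\qquad\|V\varphi\|\le Ct^{-1}\|g\|,\qquad\|\nabla\varphi\|\le C\ve^{-L}t^{-(r+1)/2}\|g\| .
\end{equation}
Moreover,
\begin{equation}\label{grad2}
\|P_1\partial_{y_l}g\|\le C\ve^{-L}\|g\| .
\end{equation}
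\end{proposition}

\begin{proof}
The point is the uniformity in $(w,\ve)$, and we obtain it by treating the parameters as variables. Choose a smooth periodic map $z\mapsto(w(z),\ve(z))$ from $\R^2$ onto $I\times[0,1]$. The fields \eqref{fields} then become $C_b^\infty$ fields on $\R^N_y\times\R^2_z$ with no $z$-component. Their brackets and their semigroup act separately on each fibre $z=\text{const}$.

By Lemma \ref{lem.ufg}, Theorem \ref{thm.KS} applies with $D=N+2$. Use it on $g(y)\zeta(z)$, where $\zeta\in C_c^\infty(\R^2;[0,1])$ equals $1$ on a period cell. We find that the inequalities of Theorem \ref{thm.KS} hold on $\R^N$, with constants independent of $(w,\ve)$.

This gives the first two bounds in \eqref{grad1}, and the third follows from \eqref{span}. Finally, \eqref{span} also gives
$$\ve^L\partial_{y_l}g=\sum_{|\beta|\le r}\big(V_\beta(c_{l\beta}g)-(V_\beta c_{l\beta})g\big).$$
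Applying $P_1$ yields \eqref{grad2}.
\end{proof}

\subsection{The critical estimate}
Let $u\in\cQ(U,\Lambda)$ and $0<\ve\le1$. For $J=[w,w+\ve]\subset I$, define
$$\rho_J(y)=\frac1\ve\int_J\chi(y,v)\,dv,\qquad\omega_J=\int_{\supp\eta\,\cap\,\{w<u<w+\ve\}}(1+|X|)\,dy .$$

\begin{lemma}\label{lem.crit}
For every $\varphi\in C_b^\infty(\R^N)$ and $1\le i\le p$,
\begin{equation}\label{crit}
|\la\eta\rho_J,V_i\varphi\ra|\le C\big(\omega_J\|V\varphi\|+\ve\|\varphi\|+\ve^K\|\nabla\varphi\|\big).
\end{equation}
\end{lemma}

\begin{proof}
For the fields $V'_l$ the left side vanishes, because $\kappa'\eta=0$. Consider $V_{j,k}$. The monomials $1,z,\dots,z^K$ are linearly independent on $(0,1)$, so there is $\psi_k\in C_c^\infty(0,1)$ with
$$\int_0^1\psi_k(z)z^{k'}dz=\delta_{kk'}\qquad(0\le k'\le K).$$
We use the test function
$$\Phi(y,v)=\frac1\ve\,\psi_k\Big(\frac{v-w}\ve\Big)\eta(y)\varphi(y).$$

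\textit{Step \#1: Isolating one field.} Since $\kappa=1$ on $\supp\eta$, Taylor's formula gives, for $y\in\supp\eta$, $z\in[0,1]$ and $0\le j\le m$,
\begin{equation}\label{taylor}
\ve^{n_j}\s_j(y,w+\ve z)\cdot\nabla\varphi=\sum_{k'=0}^Kz^{k'}V_{j,k'}\varphi+O(\ve^K\|\nabla\varphi\|).
\end{equation}
With $\s_j$ evaluated at $(y,w+\ve z)$, the definition of $\cR_j$ reads
$$-\ve^{n_j}\cR_j(\Phi)=\iint\chi(y,w+\ve z)\,\psi_k(z)\,\ve^{n_j}\big(\eta\,\s_j\cdot\nabla\varphi+\varphi\dv_y(\eta\s_j)\big)\,dz\,dy .$$
For $0<z<1$ we have
$$|\chi(y,w+\ve z)-\rho_J(y)|\le1_{\{w<u(y)<w+\ve\}} .$$
Insert \eqref{taylor}, replace $\chi$ by $\rho_J$ in the sum over $k'$, and integrate in $z$. Only the term $k'=k$ survives, and we get
\begin{equation}\label{isolate}
\big|\la\eta\rho_J,V_{j,k}\varphi\ra+\ve^{n_j}\cR_j(\Phi)\big|\le C\big(\omega_J\|V\varphi\|+\ve^H\|\varphi\|+\ve^K\|\nabla\varphi\|\big).
\end{equation}
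It remains to bound $\ve^{n_j}\cR_j(\Phi)$.

\textit{Step \#2: The diffusive fields.} For $j\ge1$, \eqref{chain} gives
$$\ve^H|\cR_j(\Phi)|\le\ve^H\Lambda\|\Phi\|_\infty\le C\ve^{H-1}\|\varphi\| .$$

\textit{Step \#3: The convective field.} For $j=0$, \eqref{quasi} gives
$$\ve^{H+1}|\cR_0(\Phi)|\le C\ve^{H-1}\|\varphi\|+\sum_{j'=1}^m\int|X_{j'}|\,\big|\ve^{H+1}(\s_{j'}\cdot\nabla_y\Phi)(y,u)\big|\,dy .$$
The extra power of $\ve$ in $n_0$ cancels the factor $1/\ve$ in $\Phi$. Indeed, with $z=(u-w)/\ve$,
$$\ve^{H+1}(\s_{j'}\cdot\nabla_y\Phi)(y,u)=\psi_k(z)\,\ve^H\big(\eta\,\s_{j'}\cdot\nabla\varphi+\varphi\,\s_{j'}\cdot\nabla\eta\big).$$
This vanishes unless $y\in\supp\eta$ and $0<z<1$. By \eqref{taylor} with $n_{j'}=H$, the sum of integrals is therefore at most
$$C\omega_J\big(\|V\varphi\|+\ve^H\|\varphi\|+\ve^K\|\nabla\varphi\|\big).$$
Since $\omega_J\le C$ and $H\ge2$, these bounds and \eqref{isolate} prove \eqref{crit}.
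\end{proof}

\subsection{The decomposition of the average}
Put $F=\eta\,(T_Iu-\min I)$. Let $h\in C_c^\infty(\R^N)$ have integral zero, and write $h_\lambda=\lambda^Nh(\lambda\,\cdot)$. We shall prove that
\begin{equation}\label{goal}
\|h_\lambda*F\|_{L^1}\le C_h\,\lambda^{-1/(L+1)}(1+\log\lambda)\qquad\text{for all }\lambda\ge1 .
\end{equation}
From now on, constants may also depend on $h$.

By duality, $\|h_\lambda*F\|_{L^1}=\la F,g\ra$, where
$$g=h_\lambda(-\,\cdot)*\operatorname{sgn}(h_\lambda*F)\in C_c^\infty(\R^N).$$
Since $h$ is the divergence of a field in $C_c^\infty$, there is $\mathbf g\in C_c^\infty(\R^N;\R^N)$ such that
\begin{equation}\label{g}
\|g\|\le C,\qquad\|g\|_{C^2}\le C\lambda^2,\qquad g=\dv\mathbf g,\qquad\|\mathbf g\|\le C\lambda^{-1}.
\end{equation}

Divide $I$ into $\lceil|I|\lambda^{1/(L+1)}\rceil$ intervals $J$ of equal length $\ve$. Then
\begin{equation}\label{eps}
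c\lambda^{-1/(L+1)}\le\ve\le\lambda^{-1/(L+1)},\qquad F=\ve\sum_J\eta\rho_J,\qquad\sum_J\omega_J\le C .
\end{equation}
For each $J=[w,w+\ve]$ we use its own semigroup $P_t=P_t^{w,\ve}$. With $t_0=\lambda^{-3}$,
$$g=(g-P_{t_0}g)+P_1g-\sum_{i=1}^p\int_{t_0}^1V_i(V_iP_tg)\,dt .$$
Pairing the three terms with $\eta\rho_J$ gives
$$\la\eta\rho_J,g\ra=\mathfrak v_J^{(1)}+\mathfrak v_J^{(2)}+\mathfrak v_J^{(3)}.$$

\subsection{The analysis of $\mathfrak v_J^{(1)}$ and $\mathfrak v_J^{(2)}$}
We have $\|\eta\rho_J\|_{L^1}\le C$, and $\lambda^{-1}\le C\ve^{L+1}$ by \eqref{eps}. The contraction property and \eqref{g} give
$$|\mathfrak v_J^{(1)}|\le Ct_0\|\mathcal Ag\|\le Ct_0\lambda^2\le C\ve .$$
Similarly, \eqref{grad2} and \eqref{g} give
$$|\mathfrak v_J^{(2)}|\le C\|P_1\dv\mathbf g\|\le C\ve^{-L}\lambda^{-1}\le C\ve .$$

\subsection{The analysis of $\mathfrak v_J^{(3)}$}
Apply Lemma \ref{lem.crit} to $\varphi=V_iP_tg$, and use \eqref{grad1}:
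$$|\mathfrak v_J^{(3)}|\le C\int_{t_0}^1\Big(\frac{\omega_J}t+\frac\ve{t^{1/2}}+\frac{\ve^{K-L}}{t^{(r+1)/2}}\Big)\,dt .$$
By \eqref{eps}, $t_0^{-1}=\lambda^3\le\ve^{-3(L+1)}$. Our choice of $K$ ensures that
$$K-L-\tfrac32(r+1)(L+1)\ge1 .$$
Therefore $|\mathfrak v_J^{(3)}|\le C(\omega_J\log\lambda+\ve)$.

\subsection{The conclusion of the proof of Theorem \ref{thm1}}
There are $|I|/\ve$ intervals. Summing the three estimates and using \eqref{eps}, we obtain
$$\la F,g\ra\le C\ve\sum_J(\omega_J\log\lambda+\ve)\le C\ve(1+\log\lambda).$$
This is \eqref{goal}.

Let $\varrho\in C_c^\infty(\R^N)$ have integral one, and put $h=2^N\varrho(2\,\cdot)-\varrho$. Then
$$F=\varrho*F+\sum_{\lambda=1,2,4,\dots}h_\lambda*F\qquad\text{in }L^1 .$$
Fix $s<s'<1/(L+1)$. Applying \eqref{goal} to $h$ and to its first derivatives gives
$$\|h_\lambda*F\|_{L^1}+\lambda^{-1}\|\nabla(h_\lambda*F)\|_{L^1}\le C\lambda^{-s'} .$$
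Hence, for $|z|\le1$,
$$\|F(\cdot+z)-F\|_{L^1}\le C|z|+C\sum_\lambda\lambda^{-s'}\min(1,\lambda|z|)\le C|z|^{s'} .$$
Thus $F$, and with it $\eta T_Iu$, is bounded in $W^{s,1}(\R^N)$. \qed

\section{Proof of Theorem \ref{thm2}}\label{s4}

\textit{Step \#1: Sufficiency.} Let $(u_n)$ be a sequence in $\cQ(U,\Lambda)$. Consider the countable family of pairs $(B,I)$ with $\overline B\times I\subset\cG$, where $B\Subset U$ is a ball with rational centre and radius, and $I$ is a compact interval with rational endpoints. For each pair, Theorem \ref{thm1} shows that $(T_Iu_n)$ is relatively compact in $L^1_\loc(B)$. After a diagonal extraction, $T_Iu_n$ converges almost everywhere in $B$ for every pair.

Let $y$ lie outside all the exceptional null sets, and suppose that
$$\liminf u_n(y)<\limsup u_n(y).$$
By hypothesis, there is $v$ strictly between these two numbers with $(y,v)\in\cG$. Since $\cG$ is open, some pair $(B,I)$ has $y\in B$ and $I$ strictly between them. Then $T_Iu_n(y)$ takes both endpoints of $I$ infinitely often, which is a contradiction. So $u_n$ converges almost everywhere, and (1) follows by dominated convergence.

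\textit{Step \#2: Necessity.} Suppose that $\cG$ misses a nonempty open set $O$. On $O$, the Lie algebra generated by $\partial_v$ and the $\s_j\cdot\nabla_y$ has rank at most $N$. Near a point where this rank attains its maximum over $O$, the rank is constant. By the Frobenius theorem, these fields have there a common first integral $\theta$ with nonvanishing gradient. In particular $\partial_v\theta=0$. Hence there are a ball $B$ and an interval $I=[v_0-\delta,v_0+\delta]$ such that
\begin{equation}\label{first}
\nabla\theta(y)\ne0,\qquad\s_j(y,v)\cdot\nabla\theta(y)=0\qquad\text{on }B\times I,\quad0\le j\le m .
\end{equation}
Put $u_n=v_0+\delta\sin(n\theta)$. These functions are smooth, and
$$\cR_j(\Phi)=\int\Phi(y,u_n)\,\s_j(y,u_n)\cdot\nabla u_n\,dy=0\qquad(0\le j\le m).$$
So they belong to $\cQ(B,|v_0|+\delta)$ with $X=0$. If $S=\dv_yf$, they are entropy solutions with $\mu=0$. Since $\nabla\theta\ne0$, we have $u_n\rightharpoonup v_0$ and $(u_n-v_0)^2\rightharpoonup\delta^2/2$. No subsequence converges in $L^1_\loc(B)$, which proves (2).

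\textit{Step \#3: The analytic case.} If $\cG=\emptyset$, apply (2). Otherwise, the determinant of some $N$ brackets is a nonzero analytic function on the connected set $\Omega\times\R$. Its zero set is null and contains the complement of $\cG$. By Fubini's theorem, (1) applies. \qed

\section{Proof of Theorem \ref{thm3} and Corollary \ref{cor}}\label{s5}

\subsection{Proof of Theorem \ref{thm3}}
Brackets are no longer available, so we freeze the coefficients. The dominating operator becomes elliptic, with a large weight on the diffusive directions.

A uniformly small change of $\psi$ changes the fields in \eqref{c1}--\eqref{c2} by an amount that is small in $L^2_\loc$, uniformly in $n$. Hence the hypothesis holds for all continuous $\psi$. Passing to a subsequence, we may assume that $(u_n)$ generates a Young measure $\nu_y$ and that $|X^n|^2dy$ converges weakly to a measure $\gamma$. It suffices to show that $\nu_{y_0}$ is a Dirac mass for almost every $y_0$.

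Almost every $y_0$ has the following properties:
\begin{itemize}
\item \eqref{nd} holds at $y_0$, and $\gamma$ has finite upper density at $y_0$;
\item $y_0$ is a Lebesgue point of each map $y\mapsto\s_j(y,\cdot)\in C([0,1];\R^N)$;
\item $y_0$ is a Lebesgue point of $y\mapsto\int h\,d\nu_y$ for every $h\in C([0,1])$.
\end{itemize}
Fix such a point. Put $b_j(v)=\s_j(y_0,v)$ and $\omega(y)=\max_{j,v}|\s_j(y,v)-b_j(v)|$.

\textit{Step \#1: The dominating matrix.} Let $J\subset[0,1]$ be a compact interval. Let $\phi$ be continuous, positive in the interior of $J$ and zero elsewhere, with integral one, and put $\vartheta(v)=\int_0^v\phi$. Take $\Theta\ge1$, set $\Theta_0=1$ and $\Theta_j=\Theta$ for $j\ge1$, and define
$$E=\sum_{j=0}^m\Theta_j\int_J\phi\,b_j\otimes b_j\,dv .$$
By \eqref{nd}, $E$ is positive definite. For a matrix $F$, let $|F|_E$ be the Hilbert--Schmidt norm of $E^{-1/2}FE^{-1/2}$.

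The two seminorms
$$\xi\mapsto\max_{j\ge1,\,v\in J}|b_j(v)\cdot\xi|\qquad\text{and}\qquad\xi\mapsto\Big(\sum_{j\ge1}\int_J\phi\,(b_j\cdot\xi)^2dv\Big)^{1/2}$$
vanish on the same subspace, so they are equivalent. Also, $E$ increases with $\Theta$. Therefore, for $v\in J$,
\begin{equation}\label{dom}
|E^{-1/2}b_0(v)|\le C_J,\qquad|E^{-1/2}b_j(v)|\le C_J\Theta^{-1/2}\quad(j\ge1),
\end{equation}
where $C_J$ does not depend on $\Theta$.

\textit{Step \#2: The decomposition.} Define the matrix fields
$$Q_n=\sum_{j=0}^m\Theta_j\int_0^{u_n}\phi\,b_j\otimes\s_j(y,v)\,dv-(\phi b_0)(u_n)\otimes\sum_{j=1}^m\s_j(y,u_n)X_j^n .$$
Apply the hypothesis with $\psi$ equal to the components of $\phi b_j$. It shows that the divergence of each row of $Q_n$ is relatively compact in $W^{-1,q}_\loc$. Write
$$Q_n=\vartheta(u_n)E+F_n+B_n+O_n,$$
where
\begin{align*}
F_n&=\sum_{j=0}^m\Theta_j\int_0^{u_n}\phi\,b_j\otimes b_j\,dv-\vartheta(u_n)E,\\
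B_n&=-(\phi b_0)(u_n)\otimes\sum_{j=1}^mb_j(u_n)X_j^n .
\end{align*}
The symmetric matrix $F_n$ lies between $-E$ and $E$, and it vanishes unless $u_n\in J$. Together with \eqref{dom}, this gives
\begin{equation}\label{three}
\begin{gathered}
|F_n|_E\le\sqrt N\,1_J(u_n),\qquad|B_n|_E\le C_J\Theta^{-1/2}|X^n|,\\
|O_n|\le C_{J,\Theta}\,\omega(y)(1+|X^n|).
\end{gathered}
\end{equation}

\textit{Step \#3: The estimate.} Along a further subsequence, all these fields converge weakly in $L^2_\loc$. A prime will denote a sequence minus its weak limit. Let $\cM$ be the operator from matrix fields to scalar functions given by
$$\widehat{\cM F}(\xi)=\frac{\xi\cdot\widehat F(\xi)\xi}{\xi\cdot E\xi}.$$
Then $\cM(eE)=e$ for scalar $e$, and $\|\cM F\|_2\le\|\,|F|_E\|_2$. By Mihlin's theorem, $\cM$ is bounded on $L^p$ for $1<p<\infty$.

Let $\eta\in C_c^\infty(\Omega)$. The row divergences of $\eta Q_n'$ tend to zero in $W^{-1,q}(\R^N)$. By Mihlin's theorem, the high-frequency part of $\cM(\eta Q_n')$ then tends to zero in $L^q$. Its low-frequency part tends to zero locally uniformly, because $\eta Q_n'\rightharpoonup0$ with fixed compact support. So $\cM(\eta Q_n')\to0$ in $L^q_\loc$.

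Put $e_n=\eta\,\vartheta(u_n)'$, so that $|e_n|\le|\eta|$. Multiply the identity
$$e_n=\cM(\eta Q_n')-\cM(\eta F_n')-\cM(\eta B_n')-\cM(\eta O_n')$$
by $e_n$ and integrate. This gives
$$\|e_n\|_2^2\le\|e_n\|_2\Big(\big\|\eta|F_n'|_E\big\|_2+\big\|\eta|B_n'|_E\big\|_2\Big)+C_{J,\Theta}\|\eta\|_4\|\eta O_n'\|_{4/3}+o(1).$$
By weak lower semicontinuity, removing a prime costs at most a factor $2$ in the upper limit. Let $h\ge1_J$ be continuous. Using \eqref{three}, Young's inequality and H\"older's inequality, we arrive at
\begin{multline*}
\int\eta^2\Var_{\nu_y}(\vartheta)\,dy\le C_N\int\eta^2\Big(\int h\,d\nu_y\Big)dy+\frac{C_J}\Theta\int\eta^2d\gamma\\
+C_{J,\Theta}\|\eta\|_4\,\|\omega\|_{L^4(\supp\eta)}\Big(\int\eta^2(dy+d\gamma)\Big)^{1/2}.
\end{multline*}
Here $\Var_\nu(\vartheta)=\int\vartheta^2d\nu-(\int\vartheta\,d\nu)^2$, and $C_N$ depends only on $N$.

Take $\eta=\eta_0((y-y_0)/\delta)$ for a fixed nonzero $\eta_0\in C_c^\infty(\R^N)$, divide by $\int\eta^2dy$, and let $\delta\to0$. The last term disappears, since $\omega$ is bounded and its averages around $y_0$ tend to zero. Next let $\Theta\to\infty$, and then let $h$ decrease to $1_J$. We obtain
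\begin{equation}\label{var}
\Var_{\nu_{y_0}}(\vartheta)\le C_N\,\nu_{y_0}(J).
\end{equation}

\textit{Step \#4: Conclusion.} If $\nu_{y_0}$ is not a Dirac mass, there are $\alpha<\beta$ with
$$c=\nu_{y_0}([0,\alpha])\,\nu_{y_0}([\beta,1])>0 .$$
For every $J\subset(\alpha,\beta)$, we have $\vartheta=0$ on $[0,\alpha]$ and $\vartheta=1$ on $[\beta,1]$. So the left side of \eqref{var} is at least $c$. But $(\alpha,\beta)$ contains infinitely many disjoint compact intervals, and their masses tend to zero. This contradiction proves the theorem. \qed

\subsection{Proof of Corollary \ref{cor}}
Let $f^n$ and $\s_j^n$ be mollifications in $x$. Extend them continuously to $v\in\R$, constant in $v$ on each side of $[0,1]$; thus $f^n=0$ there. Then $\max_v|\s_j^n-\s_j|\to0$ in $L^p(\T^d)$ for all $p<\infty$, and the same holds for $f^n$ and $\partial_vf^n$.

The uniformly parabolic problem
$$\partial_tu_n+\dv f^n(x,u_n)=\dv\Big(\sum_j\s_j^n(x,u_n)X_j^n+\frac1n\nabla u_n\Big),\qquad u_n(0)=u_0,$$
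with $X_j^n=\s_j^n(x,u_n)\cdot\nabla u_n$, has a weak solution in $L^2(0,T;H^1)\cap H^1(0,T;H^{-1})$, by the standard Schauder fixed point argument. Testing with $(u_n-1)^+$ and $u_n^-$ shows that $0\le u_n\le1$. For smooth $\psi$, the chain rule gives
\begin{multline}\label{renorm}
\partial_t\int_0^{u_n}\!\psi\,dv+\dv\Big(\int_0^{u_n}\!\psi\,\partial_vf^n\,dv-\psi(u_n)\sum_j\s_j^nX_j^n-\frac{\psi(u_n)}n\nabla u_n\Big)\\
=-\psi'(u_n)\Big(|X^n|^2+\frac1n|\nabla u_n|^2\Big)-\int_0^{u_n}\psi'\,\dv_xf^n\,dv .
\end{multline}
The last term is bounded in $L^1$ by assumption (1). Taking $\psi(v)=v$ and integrating, we see that $X^n$ and $n^{-1/2}\nabla u_n$ are bounded in $L^2$. So the right side of \eqref{renorm} is bounded in $L^1$ for every $\psi$. In addition, $u_n$, $X^n$ and $\s_j^n$ satisfy \eqref{chain2}, with a right side bounded in $L^1$ by assumption (2).

Fix $1<q<(d+1)/d$. Bounded sets of $L^1$ are relatively compact in $W^{-1,q}_\loc$. Replacing $f^n,\s_j^n$ by $f,\s_j$ under the divergences, and dropping $n^{-1}\psi(u_n)\nabla u_n$, produces errors that tend to zero in $W^{-1,q}$. Hence Theorem \ref{thm3} applies locally in $(0,T)\times\T^d$.

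Along a subsequence, $u_n\to u$ almost everywhere and $X^n\rightharpoonup X$ in $L^2$. Then $f^n(x,u_n)$, $\s_j^n(x,u_n)$ and $\psi(u_n)$ converge strongly in $L^2$. Also $\dv_x\s_j^n\to\dv_x\s_j$ in $L^1(\T^d\times(0,1))$. We may therefore pass to the limit in the weak formulation and in \eqref{chain2}. \qed

\section{Last remarks}\label{s6}

\begin{remark}[On the classical condition]
For smooth coefficients, \eqref{nd} at a point $y$ implies that $\{v;\,(y,v)\in\cG\}$ is dense. Otherwise, the span of the vectors $\partial_v^k\s_j(y,v)$ would be a proper subspace of constant dimension on some interval. Being stable under differentiation in $v$, it would not depend on $v$ there, contrary to \eqref{nd}. So Theorem \ref{thm2}(1) contains the classical criterion, and \eqref{heis} shows that it is strictly more general.
\end{remark}

\begin{remark}[On necessity with a general source]
Assume \eqref{first}, and let $u^a\neq u^b$ be two entropy solutions on $B$ with values in $I$. Test \eqref{chain} and \eqref{ent} for $u^a$ with $\zeta(\theta)\Phi$ and for $u^b$ with $(1-\zeta(\theta))\Phi$, and add. The terms containing $\zeta'$ vanish for $v\in I$ and cancel for $v\notin I$. Let $\zeta$ tend boundedly and pointwise to the indicator of $\{\tau;\,\sin n\tau>0\}$. It follows that the function equal to $u^a$ on $\{\sin n\theta>0\}$ and to $u^b$ elsewhere is an entropy solution, with $\mu$ patched in the same way. These solutions have no strongly convergent subsequence. Thus the restriction $S=\dv_yf$ in Theorem \ref{thm2}(2) serves only to supply local solutions.
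\end{remark}

\begin{remark}[On what is left open]
We do not claim that the exponent in Theorem \ref{thm1} is optimal. For Burgers' equation it gives $s<1/5$, whereas \cite{LPT} gives $s<1/3$. For smooth, nonanalytic coefficients, Theorem \ref{thm2} does not decide the case in which $\cG$ is dense but its slices fail to be dense for a set of points $y$ of positive measure.
\end{remark}

\begin{remark}[Comparison with the work of \textsc{Nariyoshi}]
The lemmas of \cite{N} concern arbitrary solutions of a linear kinetic equation and allow stochastic sources. They require coefficients independent of $y$, and their two-phase version assumes a dichotomous range and a nontransiency condition. We need none of these assumptions because we use two further properties of entropy solutions: the special form of $\chi$, and the relation \eqref{chain}. For the same reason, our theorems are not averaging lemmas for arbitrary kinetic functions. The weights $n_0=H+1$ and $\Theta\to\infty$ play the role of the restricted symbol of \cite{N}: they make the convective field decisive only in the directions that diffusion does not control.
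\end{remark}

\begin{remark}[Comparison with other works]
The use of commutators with $\partial_v$ to explain kinetic regularity is well known; see \textsc{F. Bouchut} \cite{B}. Brackets among the spatial fields themselves are what take us beyond \eqref{nd}. Truncation to short intervals of states, and the formulation \eqref{nd}, are due to \textsc{Panov} \cite{P1}; see \cite{EM} for their use with degenerate diffusion. The positive tensor $\int^u\s_0\otimes\s_0\,dv$ behind Section \ref{s5} is the one used in compensated integrability by \textsc{D. Serre--L. Silvestre} \cite{SS}. Finally, Theorem \ref{thm3} uses the parabolic dissipation of \cite{CP}, so it does not contain those earlier compactness theorems that assume only Kruzhkov-type relations.
\end{remark}

\end{document}
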